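# Lyapunov exponents of quadratic differentials in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Teichmüller geodesic flow over the moduli space of closed surfaces of genus $g$, with the Masur–Veech measure. We prove that the top Lyapunov exponent of the Hodge bundle tends to $\frac12$ as $g\to\infty$, and so does the top non-tautological exponent of the orientation double cover. The same holds for the first $g^\theta$ exponents, for any $\theta<1$.

It follows that the slowest expansion rate of the flow itself tends to $\frac12$.

The proof describes a random flat surface by a gradient field on a random cubic map. It then uses random shears that change the vertical flow but preserve the expanding Oseledets subspaces.

## 1 Introduction

Let $\mathcal Q_g$ be the space of unit-area holomorphic quadratic differentials with simple zeros on a closed surface $S$ of genus $g\ge2$. It has full measure in the unit cotangent bundle of moduli space. The Teichmüller flow $\mathrm{diag}(e^t,e^{-t})$ is ergodic on $\mathcal Q_g$ for the Masur–Veech probability measure [Ma, Ve].

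Each differential becomes the square of an Abelian differential on a branched double cover $\hat S$. The deck involution gives a splitting $H^1(\hat S;\mathbf R)=H_+\oplus H_-$, with $H_+=H^1(S;\mathbf R)$. Parallel transport along the flow, measured in the Hodge norm, has positive Lyapunov exponents
$$\lambda_1^+>\dots>\lambda_g^+\quad\text{on }H_+,\qquad 1=\lambda_1^->\lambda_2^->\dots>\lambda^-_{3g-3}\quad\text{on }H_-.$$
Both spectra are simple by [BDGGS].

**Theorem 1.1.** *As $g\to\infty$,*
$$\lambda_1^+\to\tfrac12,\qquad\lambda_2^-\to\tfrac12 .$$
*More generally, for fixed $\theta<1$, both $\lambda_i^+$ and $\lambda^-_{i+1}$ tend to $\frac12$ uniformly in $1\le i\le g^\theta$.*

Kontsevich and Zorich conjectured from computer experiments that, away from hyperelliptic components, the first non-tautological exponent tends to $\frac12$ in large genus [KZ, Zo]. The conjecture is usually stated for strata of Abelian differentials, about which we make no claim. Theorem 1.1 settles the corresponding problem for the Teichmüller flow over the whole moduli space.

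*Hyperbolicity of the flow.* The derivative of the flow has exponents $\pm1\pm\lambda_i^-$, so we obtain the following.

**Corollary 1.2.** *As $g\to\infty$, the smallest positive Lyapunov exponent of the Teichmüller flow on $\mathcal Q_g$ tends to $\frac12$, and the second largest tends to $\frac32$.*

*Leaves of foliations.* The number $\lambda_1^+$ is the growth exponent of the homology class of a long leaf of a typical measured foliation [Tr]. Theorem 1.1 says that in large genus these classes exhibit square-root cancellation.

### 1.1 Technical innovation I: A gradient field for the Masur–Veech measure

A horizontal slit decomposes the surface into rectangles, indexed by the edges of a cubic map with one face. Their heights satisfy triangle inequalities. A sine transform replaces these hard constraints by a positive gradient field on the map, and this field is a mixture of Gaussian free fields. We can therefore rewire the map at a controlled cost. The outcome is Theorem 3.1: the map is an expander, and its rectangles have controlled sizes.

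### 1.2 Technical innovation II: Independent shears

The expanding Oseledets subspaces depend on the heights of the rectangles but not on their widths. By resampling a few widths we shear different parts of the slit by independent amounts. For a small power of $g$ steps, the return map to the slit then behaves like a rapidly mixing Markov chain. This gives the upper bound.

**Theorem 1.3.** $\limsup_{g\to\infty}\max(\lambda_1^+,\lambda_2^-)\le\frac12$.

### 1.3 Technical innovation III: Large Oseledets subspaces

Mixing does not give a lower bound, because an Oseledets vector could be close to a coboundary. We follow a subspace of dimension almost linear in $g$, on which errors of smaller rank are invisible. One renormalization step reduces the expected proportion of near-coboundaries by a fixed factor. By stationarity, this proportion must be negligible.

**Theorem 1.4.** *Fix $0<\delta\le10^{-8}$ and let $k=\lfloor(6g-3)^{1-\delta}\rfloor$. For either sign,*
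$$\liminf_{g\to\infty}\frac1k\sum_{i\le k}\lambda_i^\pm\ge\frac12 .$$

### 1.4 Prior results

**Fixed genus.** Forni's spectral gap theorem [Fo] gives $\lambda_1^+,\lambda_2^-<1$. Treviño [Tr] proved that no exponent vanishes, and simplicity was proved in [BDGGS]. These results are not uniform in $g$. The regime of fixed genus and many poles was studied by Fougeron [Fou] and by Chen, Möller and Sauvaget [CMS].

**Large genus.** The sum formulas of Eskin, Kontsevich and Zorich [EKZ] imply $\liminf\lambda_1^+\ge\frac5{18}$ and $\liminf\lambda_2^-\ge\frac{11}{54}$. We know of no earlier upper bound below $1$ that is uniform in $g$. For hyperelliptic components of Abelian strata the second exponent tends to $1$, by work of Yu [Yu] and of Eskin, Kontsevich, Möller and Zorich [EKMZ].

**Methods.** Our coordinates are a version of Veech's zippered rectangles and of the linear involutions in [BL]. Counting by switchings follows McKay and Wormald [MW]. Comparing a Gaussian mixture with independent resistances through a correlation inequality is an idea used by Sellke [Se].

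### 1.5 Paper organization

We introduce the coordinates in §2 and study a random slit in §3. The shears are constructed in §4. Theorems 1.3 and 1.4 are proved in §5 and §6, and combined in §7.

### 1.6 Notation

Put $n=4g-2$ and $d=6g-3$. We fix $\eta=10^{-4}$, then $0<\delta\le\eta^2$, and then $\varepsilon>0$ small in terms of $\delta$. Set
$$\Lambda=d^{\delta^2},\qquad M=\lfloor\Lambda^2\rfloor,\qquad L=d^\varepsilon,\qquad\gamma=d^{-\eta/20}.$$
We write $X\lesssim Y$ if $X\le L^CY$ for large $g$, with an absolute exponent $C$. Multiplicative constants $c,C$ may depend on $\delta$ and $\varepsilon$. "W.h.p." means with probability $1-o(1)$ as $g\to\infty$. The Dirac mass is $\delta_0$. For operators, $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

## 2 Slits and cohomology

### 2.1 Coordinates

A *slit surface* is a quadratic differential with simple zeros, of any area, together with an oriented horizontal segment $I$ of length $d$. Let $\nu$ be the probability measure proportional to $e^{-\text{area}}$ times Lebesgue measure in period coordinates, with the initial point of $I$ marked. Forgetting $I$ and normalizing the area gives the Masur–Veech measure.

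Cutting along $I$ creates a boundary circle $\mathcal C=\mathbf R/2d\mathbf Z$. Its *top* is $[0,d]$, its *bottom* is $[d,2d]$, and its *tips* are $0$ and $d$. The two sides are glued by $\rho(x)=-x$.

Draw the three vertical *prongs* from each zero, and the two from each tip, until they meet $I$. Give each tip a third prong of length zero. The feet of the prongs are $2d$ *corners*, which divide $\mathcal C$ into $2d$ intervals called *ends*. The prongs cut the surface into $d$ rectangles, each with two ends, a width $w_\alpha$ and a height $h_\alpha$. Let $\sigma:\mathcal C\to\mathcal C$ exchange the endpoints of each vertical segment across a rectangle. The first return map of the vertical flow is $T=\rho\sigma$.

The zeros and tips are the vertices, and the rectangles are the edges, of a cubic map $G$ with $n$ vertices and one face. Such a map has no loops. If $\alpha,\beta$ are the edges adjacent to corner $i$ and $\beta'$ is the third edge at its vertex, the prong at $i$ has length
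$$a_i(h)=\tfrac12(h_\alpha+h_\beta-h_{\beta'}).$$
Write $|w|=\sum w_\alpha$. Let $w_{\rm top}$ and $w_{\rm bot}$ be the total widths of the rectangles with both ends on the top, and on the bottom. We call these rectangles *one-sided*.

**Lemma 2.1.** *The measure $\nu$ is proportional to*
$$\sum_G\sum_{i,j}\delta_0(|w|-d)\,\delta_0(w_{\rm top}-w_{\rm bot})\,\delta_0(a_i)\,\delta_0(a_j)\,e^{-\langle w,h\rangle}\,dw\,dh .$$
*Here $G$ ranges over rooted cubic maps with one face and $n$ vertices, the corners $i,j$ are the tips, and all widths and all other prongs are positive.*

*Proof.* Gluing rectangles inverts the construction, so only the normalization on each cell needs checking. Let the length of $I$ vary. This length and all periods are integral exactly when all widths and prongs are integers.

On $\mathbf Z^d$ the functional $w_{\rm top}-w_{\rm bot}$ is onto $\mathbf Z$. Integer prongs correspond to those $h\in\mathbf Z^d$ with even sum at every vertex, a lattice of index $2^{n-1}$. On this lattice $(a_i,a_j)$ is onto $\mathbf Z^2$, since each tip has an edge not incident to the other. So the covolume is the same in all cells. ∎

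### 2.2 Representing classes

Identify $\mathcal C$ with the two lifts of $I$ to $\hat S$. Represent $c\in H^1(\hat S;\mathbf R)$ by a closed form vanishing near both lifts, and let $v(x)$ be its integral along the vertical segment from $x$ to $Tx$. The function $v$ is constant on ends and determines $c$. It is unique up to multiples of $v_0=1_{\rm top}\circ T-1_{\rm top}$. The height function $h$ represents the tautological class of exponent $1$. Classes in $H_\pm$ have representatives with $v\circ\sigma=\mp v$, and $v_0\circ\sigma=v_0$.

The next lemma is the standard fact that the Oseledets filtration depends on only one of the two foliations [KZ].

**Lemma 2.2.** *For each $k$, the space of representatives of the sum of the top $k$ Oseledets lines in $H_\pm$ is almost surely a function of $(G,i,j,h)$.*

*Proof.* This sum is characterized by its decay rate under the backward flow. Surfaces with the same $(G,i,j,h)$ are joined by a path with constant imaginary periods. They are therefore related by a piecewise affine map with derivatives of the form $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$. Flowing backward for time $t$ replaces $b$ by $be^{-2t}$. The quasiconformal distortion stays bounded, so the two Hodge norms stay comparable. ∎

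### 2.3 Induction

Choose a uniformly positioned subinterval $I'\subset I$ of length $d/\Lambda$, with circle $\mathcal C'\subset\mathcal C$. After flowing for time $\log\Lambda$, the surface with slit $I'$ again has law $\nu$. We call this an *induction step*.

The orbits of $T$ between visits to $\mathcal C'$ form *towers*. Let $Bv$ be the function on $\mathcal C'$ obtained by summing $v$ along towers. If $v$ represents $c$, so does $Bv$. Put
$$N(v)^2=\int_{\mathcal C}v^2/h .$$
By Cauchy–Schwarz, any union of towers contributes no more to $N(Bv)^2$ than to $N(v)^2$. Flowing then multiplies $N$ by $\Lambda$, and the $L^2$ norm by $\Lambda^{1/2}$.

**Lemma 2.3.** *Give an invariant subquotient of $H_\pm$ a volume element depending measurably on the slit surface. Suppose its logarithmic growth over $J$ induction steps is bounded on one side by a constant. Then the expected growth is $J\log\Lambda$ times the sum of the exponents of the subquotient.*

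*Proof.* This holds for the Hodge volume, whose logarithmic growth is bounded. The two growths differ by $\psi_J-\psi_0$, where $\psi_J$ and $\psi_0$ have the same law. Truncating both shows that the positive and negative parts of $\psi_J-\psi_0$ have equal expectations. One of them is bounded. ∎

## 3 Geometry of a random slit

Call an end *wide* if its width exceeds $d^{-20\eta}\max(D,d^{0.6})^{1/2}$, where $D$ is its distance from the tips. Let $Z$ be the $d^{0.61}$-neighbourhood of the tips in $\mathcal C$. Let $\mathcal W$ be the set of $y$ such that $\rho y$ is within $d^{0.51}$ of a wide end.

**Theorem 3.1.** *Under $\nu$, the slit is w.h.p. good, meaning that the following hold.*

- **(G1)** *Every set $V$ of at most $n/2$ vertices has edge boundary $|\partial V|\gtrsim|V|$.*
- **(G2)** *If $U$ is a union of $s$ arcs with $N$ ends in total, then $\lesssim N^2/d+s$ edges have both ends in $U$.*
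- **(G3)** *Let $U$ be a union of two arcs with $N$ ends in total, and let $N^2b\le d/L^2$. Then only $\lesssim1$ ends $e\in U$ have $\sigma e$ within $b$ places of $\sigma e'$ for another $e'\in U$.*
- **(G4)** *Take an arc of $N$ ends and $t\ge1$. Among the edges at vertices with a corner in the arc, $\lesssim1+N/t^2$ have $w>t$ or $h<1/t$, and $\lesssim1+N/\sqrt t$ have $w<1/t$.*
- **(G5)** *All rectangles satisfy $d^{-60}\le w\lesssim\sqrt d$ and $d^{-3}\le h\lesssim1$.*
- **(G6)** *If $e$ is a wide end at distance at least $d^{0.63}/2$ from the tips, then $\sigma e$ is disjoint from $Z\cup\mathcal W$.*

We will often use the following consequences of (G4) and (G5). An arc of length $\ell$ meets $\lesssim1+\ell$ ends. An arc of $N$ ends has length $\lesssim N+\sqrt d$. Any $N$ ends have total length $\lesssim\sqrt{Nd}$. There are $\lesssim d^{40\eta}$ wide ends.

We first work without tips. Let $\mathcal H$ be the cone where all $a_i>0$, and let $\mu$ be the probability measure proportional to
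$$\sum_G\delta_0(|w|-d)\,1_{\mathcal H}(h)\,e^{-\langle w,h\rangle}\,dw\,dh .$$
The Dirac mass only fixes the symmetry $(w,h)\mapsto(tw,h/t)$. Fixing it by $h$ instead shows that the areas $w_\alpha h_\alpha$ are independent standard exponentials, independent of $G$ and of $h$ up to scale.

### 3.1 The dual field

Let
$$\kappa(s)=\tfrac12\log\coth\tfrac{|s|}2=\sum_{l\text{ odd}}\frac{e^{-l|s|}}l .$$
For a connected loopless multigraph $H$, let $\mathcal Z(H)$ be the integral of $\prod_{uv\in H}\kappa(s_u-s_v)$ over functions $s$ modulo constants. The normalized integrand defines a random field $s$, which we take to have sum zero.

**Lemma 3.2.** *Under $\mu$, the map $G$ has probability proportional to $\mathcal Z(G)$. Given $G$, we can write $w=d\tilde w/|\tilde w|$, where for each edge $\alpha=uv$,*
$$|e^{s_u}-e^{s_v}|\,Y_\alpha\le\tilde w_\alpha\le(e^{s_u}+e^{s_v})\,Y_\alpha .$$
*The $Y_\alpha$ are independent of each other and of $s$, with $\mathbb P(Y_\alpha>t)=1/(1+t^2)$.*

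*Proof.* The indicator of the triangle inequalities is
$$\frac4\pi\int_0^\infty\sin(h_1x)\sin(h_2x)\sin(h_3x)\,\frac{dx}x,$$
and the truncated integrals are uniformly bounded. Apply this at each vertex. Integrating over a height gives the positive kernel
$$k(w;x,y)=\int_0^\infty e^{-wh}\sin(hx)\sin(hy)\,dh=\frac12\int_{(x-y)^2}^{(x+y)^2}\frac{w\,dz}{(w^2+z)^2}.$$
By dominated and monotone convergence,
$$\int_{\mathcal H}e^{-\langle w,h\rangle}dh=(4/\pi)^n\int\prod_{\alpha=uv}k(w_\alpha;e^{s_u},e^{s_v})\,ds .$$
As a measure in $w$, the kernel has mass $\kappa(s_u-s_v)$, and it is a mixture of the laws of $\sqrt z\,Y$. Adding a constant to $s$ rescales $w$. Integrating over this constant removes the Dirac mass. ∎

**Lemma 3.3.** *Suppose $H$ has degrees at most $6$.*

(a) *If a flow $\phi$ has divergence $b$ and $\|\phi\|_\infty\le0.9$, then $\mathbb Ee^{\langle b,s\rangle}\le e^{C\|\phi\|_2^2}$.*

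(b) *Modulo constants, the conditional density of $s_u$ given the other values is bounded in $L^p$ for each $1\le p<\infty$. This persists under a tilt $e^{\langle b,s\rangle}$ as in (a).*

(c) *For $u\ne v$, we have $c\,\mathrm{dist}(u,v)^{-1/2}\le\mathcal Z(H+uv)/\mathcal Z(H)\le C$.*

*Proof.* The series for $\kappa$ shows that $\kappa/\int\kappa$ is a centred Gaussian density with a random variance $R$, and that $\mathbb Ee^{t^2R/2}<\infty$ for $|t|<1$. So $s$ is a Gaussian free field with random resistances $R_\alpha$. By the matrix-tree theorem, their density with respect to independent copies of $R$ is proportional to
$$\Big(\sum_{\text{spanning trees }\mathcal T}\ \prod_{\alpha\notin\mathcal T}R_\alpha\Big)^{-1/2}.$$
This is decreasing. By Harris's inequality, the resistances are stochastically dominated by independent ones. Thomson's principle bounds the conditional variance of $\langle b,s\rangle$ by $\sum\phi_\alpha^2R_\alpha$, which proves (a).

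The ratio in (c) equals $\mathbb E\kappa(s_u-s_v)$. The conditional variance of $s_u-s_v$ has mean $O(\mathrm{dist}(u,v))$, which gives the lower bound.

The function $e^{|s|}\kappa(s)$ is at least $1$ and is uniformly in $L^p$ on unit intervals. The density in (b) is a product of at most six of its translates and a function with Lipschitz logarithm. Its $L^p$ norm on each unit interval is therefore at most a constant times its mass there. This proves (b). Since $\kappa\in L^2$, the upper bound in (c) follows. ∎

### 3.2 Switchings

We realize all maps as pairings of the half-edges of $n$ labelled trivalent vertices.

**Lemma 3.4.** *Let $\alpha_1,\dots,\alpha_t$ be distinct edges of $G$. Let $v_1,\dots,v_t$ be vertices at distance at least $3$ from these edges and from each other. One can choose an edge $\beta_l$ at each $v_l$, and re-pair the four half-edges of each pair $\alpha_l,\beta_l$, so that the new map $G'$ has one face and*
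$$\mathcal Z(G')\ge\big(c/\sqrt{\operatorname{diam}G}\big)^t\,\mathcal Z(G).$$

*Proof.* Treat one pair at a time, and view edges as chords joining their two ends. Two of the three corners of $v_l$ lie on the same side of $\alpha_l$, so some chord $\beta_l$ at $v_l$ does not cross $\alpha_l$. Use the other non-crossing pairing of the four ends. This multiplies the face cycle by two crossing transpositions, which leaves it a single cycle.

For the weight, add all new edges before deleting any old ones, and apply Lemma 3.3(c). The second new edge of each pair joins vertices at distance at most $3$. ∎

In each application there are at least $(cn)^t$ choices of the $v_l$. The map $G$ is recovered from $G'$ and the pairs of half-edges that formed the $\alpha_l$. The $v_l$ are then known up to $2^t$ choices. So if these pairs can be specified in $\mathcal N$ ways given $G'$, the family of maps considered has probability at most
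$$\mathcal N\,\big(C\sqrt{\operatorname{diam}G}/n\big)^t.\tag{3.1}$$

**Proposition 3.5.** *Fix $R$. Outside an event of $\mu$-probability $O(d^{-20})$, the map satisfies (G1)–(G3) and:*

(i) *$\operatorname{diam}G\le L$, and $|\partial V|\ge c|V|$ whenever $|V|\le n/L$, with $c$ independent of $R$;*

(ii) *there are at most $L$ disjoint cycles of length at most $3R$.*

*Proof.* **(i).** Assume $\operatorname{diam}G\le D$. Suppose a connected set $V$ has $m\le n^{1-\varepsilon/4}/\sqrt D$ vertices and $|\partial V|<m/2$. Switch $t=\lceil m/4\rceil$ of its edges lying outside a spanning tree of $V$. The set remains connected, so $\mathcal N\le nC^mm^t$. By (3.1), the total probability for $m\ge m_0$ is $O(d^{-20})$, where $m_0$ is a large constant.

If there is no such set, balls grow exponentially up to this size, and $\operatorname{diam}G\le Cn^{\varepsilon/4}\sqrt D\log n$. Starting from $D=n$ and repeating boundedly many times proves (i). We assume (i) from now on.

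**(ii).** Switch one edge in each of $t=\lceil L\rceil$ cycles. Here $\mathcal N\le(Cn)^t/t!$.

**(G2).** We may assume $s\le N\le n/10^4$. An arc is a walk in $G$ that always turns the same way, so it is determined by its first end and its length. Trace the arcs in order. Call a step a *hit* if it crosses a new edge to a vertex already seen.

The traced graph has at most $2s$ leaves. An endpoint of a twice-traced edge has degree three in it, unless an arc starts or stops there. So the number of twice-traced edges is $O(\text{hits}+s)$.

Switch the first $t=\lceil L(N^2/d+s)\rceil$ hits, with the $v_l$ away from the traced graph. To recover $G$ by retracing, we need the arcs, the times of these hits, and their half-edges of arrival. Thus $\mathcal N\le(2d)^{2s}\binom Nt(6N)^t$, and (3.1) is superpolynomially small.

**(G3).** Removing $U\cup\sigma U$ cuts the circle into gaps. Suppose $e\in U$ and $\sigma e$ is adjacent to an end of $U\cup\sigma U$. Then some edge at their common vertex has both its ends in or next to $U$. By (G2) this happens $\lesssim1$ times. It therefore suffices to exclude $3t$ nonempty gaps of at most $b$ ends each, where $t=\lceil L\rceil$.

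Choose one edge in each gap as follows. If the last edge of the gap is crossed only once in it, choose that edge. It is specified by the start and length of the gap and by its half-edge of arrival, in $O(N^2b)$ ways.

Otherwise the gap contains a *lasso*, meaning an arc that begins and finishes with the two ends of one edge. This edge is incident to a vertex visited by $U$. If the second edge of a lasso is crossed twice in it, its interior splits into two lassos, and we pass to the shorter one. After $l$ such steps we reach a lasso of length at most $2^{-l}b$ whose penultimate edge is crossed only once in it. Choose that edge. The $l$ turns and the final length specify it, giving $O(Nb\log d)$ possibilities.

Each chosen edge occurs in at most one other gap. So we can retain $t$ gaps, none containing the chosen edge of another. Switch their edges, with the $v_l$ away from $U$ and these gaps. Then $\mathcal N\le Cd^4(CN^2b\log d)^t$, which suffices.

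**(G1).** Suppose $|\partial V|\le L^{-11}|V|$ for some $V$ with $|V|\le n/2$. Replace $V$ by the smaller side of a cut minimizing $|\partial V|/(|V||V^c|)$. Both sides are then connected, and $|\partial V|\le t:=\lfloor n/L^{10}\rfloor$. By (i), $|V|\ge n/L$.

Choose $t$ of the at least $n/(3L)$ edges of $V$ outside a spanning tree. Extending a maximal family of separated three-edge stars gives a spanning tree of $V^c$ with $cn$ leaves. Choose the $v_l$ among these leaves, away from $\partial V$. Both sides remain connected in $G'$, and the cut has at most $3t$ edges.

We claim that $G'$ has at most $2^LC^t$ cuts of at most $3t$ edges whose sides are connected and *large*, meaning of size at least $n/L$. Select such cuts successively, as long as one splits an atom of the partition generated so far into two large parts. After $s$ selections, (i) shows that the small atoms have total size $O(st)$. Hence the number of large atoms increases at each step, and we stop with $s\le L$.

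Every cut now differs from a union of large atoms in $O(Lt)$ vertices. By (i), two cuts associated with the same union differ in only $O(t)$ vertices. Fix one such cut. Each component of its symmetric difference with another touches its boundary, since both sides of the other are connected and large. This leaves $C^t$ choices and proves the claim.

Thus $\mathcal N\le2^L(Ct)^t$. We also had at least $(n/(3Lt))^t$ choices of the $\alpha_l$. The probability is at most $2^L(CL^2t^2/n^2)^t$. ∎

### 3.3 Widths

Fix a map satisfying Proposition 3.5. For every $b$ there is a flow whose divergence is $b$ minus its mean, with
$$\|\phi\|_2\le C\|b\|_2+d^{-1/5}\|b\|_1.\tag{3.2}$$
To see this by duality, take a function of mean zero and Dirichlet energy one. Truncate it at its $\lceil\sqrt n\rceil$-th largest and smallest values. The part removed has bounded $\ell^2$ norm, by (i) and Cheeger's inequality. By (G1), the truncation is $\lesssim n^{-1/4}$ everywhere.

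The unit current from a vertex to the uniform measure is at most $1$ on each edge, and has bounded energy by (3.2). Lemmas 3.2 and 3.3 therefore give, for every edge,
$$\mathbb E\tilde w_\alpha^{0.9}\le C,\qquad\mathbb E\tilde w_\alpha^{-1/2}\le C.\tag{3.3}$$

Call an edge *exceptional* if it is within distance $R$ of a cycle of length at most $3R$. There are $\lesssim1$ such edges. Fix $m$, and take $m$ other edges at mutual distance greater than $3R$. Send mass $2$ from one endpoint of each, evenly, to its sphere of radius $R$. This flow is at most $2/3$. If $R$ is large in terms of $m$, then (3.2) completes it by a flow of norm at most $0.1$. Using this flow and its multiple by $-1/4$, we get
$$\mathbb P(\text{all }m\text{ have }\tilde w>t)\le Ct^{-2m},\qquad\mathbb P(\text{all }m\text{ have }\tilde w<1/t)\le Ct^{-m/2}.\tag{3.4}$$

**Lemma 3.6.** *There is a constant $m_1$ such that, with probability $1-O(d^{-20})$, the $\tilde w_\alpha$ satisfy the width bounds in (G4), all exceed $d^{-50}$, and every connected set of $m_1$ edges contains one with $\tilde w\ge L^{-3}$.*

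*Proof.* For (G4), apply Markov's inequality to the number of separated $m$-tuples in (3.4), with $m$ large. Then take a union bound over arcs and dyadic $t$. The second assertion follows from (3.3).

For the third, there are $O(d)$ connected sets of $m_1$ edges, and each contains an induced matching of size proportional to $m_1$. If $\tilde w_{uv}<L^{-3}$, then one of $Y_{uv}$, $|s_u-s_v|$, $e^{s_u}$ is $O(1/L)$. The first two alternatives hold for $m$ given edges of the matching with probability $O(L^{-m/2})$, by Lemma 3.3(b). For the third, apply (3.2) with $b$ equal to $-c/\sqrt m$ on the $m$ vertices. This gives probability $O(L^{-c\sqrt m})$. Take $m_1$ large. ∎

We also take $R\ge m_1$. The next estimate holds for every map.

**Lemma 3.7.** *Let $\omega$ be the minimum of $w_{\rm top}+w_{\rm bot}$ over all choices of tips. Then $\mathbb E_\mu[\omega^{-3/2}\mid G]\le C$.*

*Proof.* Every vertex other than a tip has two corners on one side of the slit, and hence a one-sided edge. Given a vertex $v$, choose such an edge $\alpha_1$ at $v$, or at a non-tip neighbour if $v$ is a tip. In the latter case, set aside an edge leading to this neighbour.

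Without using that edge, $v$ is within four steps of a non-tip vertex not on $\alpha_1$. This holds even if the edge is a bridge, since the side of $v$ then has at least three vertices. Choose a one-sided edge $\alpha_2$ at this vertex. We have found non-parallel one-sided edges, joined to $v$ by edge-disjoint paths of bounded length.

Send a flow of $3/4$ along each path. For any edge $\beta$ at $v$, Lemma 3.3 gives
$$\mathbb E\big[(e^{s_v}Y_\beta)^{3/2}(\tilde w_{\alpha_1}\tilde w_{\alpha_2})^{-3/4}\big]\le C.$$
The two singular factors are integrated one after the other using part (b), which is possible because the edges are not parallel. Only boundedly many pairs $\alpha_1,\alpha_2$ occur for each $v$ as the tips vary. Summing over $\beta$ shows that $d/\omega$ has $L^{3/2}$ norm $O(d)$. ∎

### 3.4 Proof of Theorem 3.1

Let $\mu_{ij}$ be $\mu$ with the conditions $a_i,a_j>0$ replaced by $\delta_0(a_i)\delta_0(a_j)$. For fixed $(G,w)$ put $F=\int_{\mathcal H}e^{-\langle w,h\rangle}dh$, and define $F_i,F_{ij}$ by the same replacement. Set $z_i=F_i/F$ and $z_{j|i}=F_{ij}/F_i$. The $(G,w)$-marginal of $\mu_{ij}$ is $z_iz_{j|i}\,\mu$.

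**Step 1: the tips are evenly distributed.** Give height $4$ to the edge opposite corner $i$, height $2$ to the other two edges at that vertex, and height $3$ to all others. This vector $u^i$ has $a_i=0$ and all other prongs at least $\frac12$. So each $a_i$ defines its own facet of $\mathcal H$. Integration by parts on the cone and on a facet gives
$$\sum_ja_j(u)z_j=\langle w,u\rangle,\qquad\sum_ja_j(u)z_{j|i}=\langle w,u\rangle\ \text{ if }a_i(u)=0.$$
In particular, $\sum z_j=2d$ and $\sum_jz_{j|i}\le8d$.

Let $\phi$ be a function on ends that changes by at most $d^{-1/2}$ between neighbours. Let $\phi(j)$ be its mean on the two ends at corner $j$. The vector $u_\alpha=\phi(e)+\phi(\sigma e)$, where $e$ is an end of $\alpha$, has $a_j(u)=\phi(j)+O(d^{-1/2})$. Hence
$$\sum_j\phi(j)z_j=\int_{\mathcal C}\phi+O(\sqrt d).\tag{3.5}$$
If $\phi(i)=0$, the same holds for $z_{j|i}$, after subtracting the constant $2a_i(u)$ from $u$.

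**Step 2: balancing the two sides.** Under $\mu_{ij}$, condition on $h$, on $w_{\rm top}+w_{\rm bot}$, on the proportions within each of the two one-sided groups, and on the other widths. The ratio $x=w_{\rm top}/(w_{\rm top}+w_{\rm bot})$ has density
$$f(x)\propto x^{n_1-1}(1-x)^{n_2-1}e^{-bx},$$
where $n_1,n_2$ are the sizes of the groups. Near $\frac12$ we have $|(\log f)''|=O(d)$. Therefore
$$f(\tfrac12)\le C\sqrt d\ \mathbb P\big(|x-\tfrac12|\le d^{-1/2}\big).\tag{3.6}$$

We also need to transfer statements about areas. Adding $t_1(2,\dots,2)+t_2u^i$ to $h$, with $0<t_1,t_2<d^{-10}$, shows that
$$\mu_{ij}(\mathcal A)\le Cd^{20}\,\mu\big(h\text{ is within }O(d^{-10})\text{ of }\mathcal A\big).\tag{3.7}$$

We claim that the total mass of $\sum\delta_0(w_{\rm top}-w_{\rm bot})\mu_{ij}$ is $\gtrsim d$. By (3.3) and (3.4), with $\mu$-probability at least $\frac12$ we have $\omega\ge cd$, and the ends of width at most a constant $C_0$ cover 99% of $\mathcal C$. On this event, divide $\mathcal C$ into antipodal pairs of equal arcs of length about $C_1\sqrt d$, with $C_1\gg C_0$. These ends cover at least half of at least 90% of the arcs. Apply (3.5) to trapezoidal functions supported in those arcs. It follows that the event $|w_{\rm top}-w_{\rm bot}|=O(\sqrt d)$, $\omega\ge cd$ has $\sum\mu_{ij}$-mass at least $cd^{3/2}$.

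By (3.7), we may also require that the area of each group is within $O(\sqrt{d\log d})$ of its size. Then $|x-\frac12|=O(d^{-1/2})$ and $|(\log f)'(x)|=O(\sqrt{d\log d})$. So $f(\frac12)\ge e^{-C\sqrt{\log d}}f(x)$, and the claim follows.

Now let $\mathcal A$ depend only on $(G,i,j,w)$. Let $\mathcal A^+$ be its enlargement allowing each width to change by a factor $1+O(d^{-1/2})$. The claim and (3.6) give
$$\nu(\mathcal A)\lesssim\mathbb E_\mu\Big[\frac1{\omega\sqrt d}\sum_{i,j}z_iz_{j|i}\,1_{|w_{\rm top}-w_{\rm bot}|\le2\sqrt d}\,1_{\mathcal A^+}\Big].\tag{3.8}$$

**Step 3: the map and the widths.** By Lemma 3.7, the total weight in (3.8) has $L^{3/2}$ norm $O(d^{3/2})$. So the exceptional events of Proposition 3.5 and Lemma 3.6 contribute $o(1)$.

Outside these events, put $w_*=\max\tilde w_\alpha$. Then $d\lesssim|\tilde w|\lesssim d+w_*$ and $\tilde w_{\rm top}+\tilde w_{\rm bot}\gtrsim d$. The indicator in (3.8) places $j$ within $2\sqrt d$ of the antipode of $i$. By (3.5) and $\sum_jz_{j|i}\le8d$, the total weight is
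$$\lesssim\Big(1+\frac{\min(w_*,d)}{\sqrt d}\Big)\frac d\omega\lesssim1+\frac{w_*}{\sqrt d}.\tag{3.9}$$

Consider the event $w_*>L^C\sqrt d$, with the maximum attained at $\beta$. Non-exceptional edges contribute $o(1)$ by (3.4), if the absolute constant $C$ is large. Exceptional edges with $w_*\le d$ contribute $\lesssim d^{-0.4}$ by (3.3).

If $\beta$ is exceptional and $w_*>d$, use the edges $\alpha_1,\alpha_2$ from Lemma 3.7 for the endpoint $v$ of $\beta$ with larger $s_v$. The weight is then
$$\lesssim d^{-0.1}e^{s_v}Y_\beta(\tilde w_{\alpha_1}\tilde w_{\alpha_2})^{-0.2}.$$
Its expectation is $\lesssim d^{-0.1}$: use $0.6$ times the unit current from $v$, together with flow $0.2$ along each of the two paths.

We may thus assume $w_*\lesssim\sqrt d$. Then $w$ and $\tilde w$ agree up to a factor $L^{O(1)}$, and the weight is $\lesssim1$. This proves (G1)–(G3) and the width bounds in (G4) and (G5). Also, by (3.3), all exceptional edges have $w\gtrsim1$ w.h.p. under $\nu$.

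For (G6), equations (3.5) and (3.8) give weight $\lesssim(\ell+\sqrt d)/d$ to tips in any prescribed arc of length $\ell$. There are $\lesssim d^{0.37+40\eta}$ ends wide enough to be $e$ in (G6). Each excludes tip positions of length $O(d^{0.61})$ through the condition on $Z$.

For the condition on $\mathcal W$, count pairs of ends that are simultaneously wide for some position of the tips. Fix their dyadic distances from the tips. The nearer end has $\lesssim d^{0.4+40\eta}$ choices, and the other then has $\lesssim d^{40\eta}$, by (G4). Each pair excludes tip positions of length $O(d^{0.51})$. The total excluded weight is $o(1)$, even with all tolerances doubled. This proves (G6).

**Step 4: the heights.** Under $\mu$, the following statements fail with superpolynomially small probability. All areas are at most $L$. For each set of edges in (G4) and each $t$, if more than $L$ have $h<1/t$, then at least a tenth of those have $w>t$. By (3.6) and (3.7), both transfer to $\nu$ up to constant factors, for $t\le d$. This completes (G4).

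By Lemma 3.6 and Step 3, the edges narrower than a suitable $L^{-C}$ form a forest with components of bounded size. All other edges have $h\lesssim1$. Applying the triangle inequality from the leaves of this forest gives $h\lesssim1$ everywhere.

Finally, fix $(G,i,j,w)$ and another corner $l$. The prong lengths define a circulation on directed edges, with weight $a_l$ on each of the two turns through corner $l$. Decompose it into simple cycles. One of them gives heights $0\le u\le2$ with nonnegative prongs, $a_i(u)=a_j(u)=0$ and $a_l(u)\ge1$. Translation by $tu$ shows that $\nu(a_l<t)\le2dt$. Taking $t=d^{-3}$ completes (G5). ∎

## 4 Independent shears

Throughout this section we start from a good slit, which we call the *reference*.

### 4.1 Resampling the widths

Number the top ends $1,\dots,N_0$, and choose $\xi$ uniformly in $[0,1]$. Give end $l$ the coordinate
$$\xi+d^\eta\log\frac l{N_0+1-l}.$$
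The ends with coordinates between two consecutive integers form a *block*. We keep only blocks at least $d^{0.6}$ places from the tips. There are $\lesssim d^\eta$ of them.

The ends of a block with coordinate within $d^{-4\eta}$ of an integer form its two *buffers*. A block $A$ at $D$ places from the nearest tip has order $Dd^{-\eta}$ ends, and each buffer has order $Dd^{-5\eta}$. Put $r_A=\sqrt D\,d^{-10\eta}$. The *footprint* of $A$ is $A\cup\rho A$.

Let $\mathcal B$ be the union of $Z$, the top ends with coordinate within $2d^{-4\eta}$ of an integer, and their images under $\rho$.

In each buffer choose $\lfloor Dd^{-7\eta}\rfloor$ interior corners, so that all their vertices are distinct, non-adjacent and different from the tips. A greedy choice in order of increasing $D$ works, and it does not use the widths. The rectangles at these vertices are *springs*.

**Lemma 4.1.** *One can resample the widths of the springs, preserving the joint law of $\xi$ and the slit surface, so that w.h.p. the following holds conditionally on the reference, $\xi$ and auxiliary randomness.*

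*There are independent shifts $\theta_A$, each uniform on an interval that contains $0$ and has length between $r_A$ and $2r_A$. Identify points of non-spring ends before and after resampling. If such a point $y\notin\mathcal B$ lies in the footprint of $A$, it is now glued to $-y-\theta_A$. If this position is in a spring end, the point glued to $y$ is also in a spring end.*

*Proof.* At a chosen corner, add $t$ to the two adjacent widths and subtract $t$ from the third width at the vertex. This inserts length $2t$ at that corner and no net length at the other two.

Pair the corners in the two buffers of each block, and use opposite parameters in each pair. This translates the part of the block between its buffers. It moves no non-spring end outside the block.

By Lemma 2.1, the parameters of the pairs are independent given all other data. Each has an exponential density on an interval, with logarithmic slope $\lesssim1$. By (G4), most pairs in a block have all six widths at least $d^{-5\eta}$. The total translation therefore has a log-concave density $f_A$ with standard deviation at least $c\sqrt Dd^{-8.5\eta}$. Hence $r_A\sup f_A=O(d^{-1.5\eta})$.

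Choose a level uniformly between $0$ and the value of $f_A$ at the reference. W.h.p., for every block the corresponding superlevel interval has length at least $r_A$. Divide it into equal intervals of length in $[r_A,2r_A]$, leaving it whole if it is shorter. Resample the parameters conditionally on the level and on the interval containing the translation. A conditional resampling preserves the law, and the translation is uniform on that interval. ∎

Probabilities in the rest of this section are over the shifts, and $T$ is the resampled return map.

### 4.2 Orbits avoid their past

Write $x_i=T^ix$ and $y_i=\sigma x_i$. Two points are *close* if their images in the reference slit are within $d^{1-\eta/2}$. Points in one footprint are close.

Call $x$ a *start* if it is not in a spring and $y_0\notin\mathcal B\cup\mathcal W$. Its orbit is *regular* if, for $1\le i\le M$:

- $x_i$ lies neither in a spring nor in a rectangle with a wide end;
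- $y_i\notin\mathcal B\cup\mathcal W$;
- $y_i$ is close to no earlier $y_j$.

A *window* is an arc of length at most $4r_A$ in the footprint of $A$. By (G4), any $N$ non-wide ends meeting a window have total length
$$\lesssim r_A\big(\sqrt{N/r_A}+d^{-10\eta}\big).\tag{4.1}$$
Cutting an arc into pieces and applying (G3) gives a second estimate. Among $N$ consecutive ends, the number whose partner lies in a given arc of $b$ ends is
$$\lesssim1+N\sqrt{b/d}.\tag{4.2}$$

**Lemma 4.2.** *The orbit of any start is regular with probability at least $1-\gamma$.*

*Proof.* If the orbit is regular so far, its current shift has not been used. So its next point is uniform on a window of length at least $r_A$ that contains no wide end. The next crossing must avoid:

- $O(M)$ arcs of $\lesssim d^{1-\eta/2}$ ends, coming from earlier crossings;
- $\lesssim d^\eta$ arcs of $\lesssim d^{1-5\eta}$ ends, coming from buffers;
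- $\lesssim d^{40\eta}$ arcs of $\lesssim d^{0.61}$ ends, coming from $Z$, $\mathcal W$ and the wide ends.

Moreover, an end $e$ in the window can be a spring only if one of $\sigma(e-1),\sigma e,\sigma(e+1)$ lies in a buffer. By (4.2) and (4.1), the step fails with probability $\lesssim\sqrt M\,d^{-\eta/8}$. Sum over $M$ steps. ∎

### 4.3 Mixing

Let $K$ be the Markov kernel sending $y$ in the footprint of $A$ to $-y-\theta_A$, with a fresh shift, wrapping cyclically within $A$ or $\rho A$. To define $K$ everywhere, treat the remainder at each tip as one more block, with $r=d^{0.3-10\eta}$. Then $K$ is symmetric and doubly stochastic, and
$$\|K\|_2^2\le d^{0.6}.\tag{4.3}$$
Let $\sigma_\circ$ be composition with $\sigma$, killed on rectangles with a wide end. The law of a regular orbit is dominated by that of the killed chain $K\sigma_\circ$.

**Lemma 4.3.** *There is $m_*\lesssim1$ such that, for $m\ge m_*$ and every sub-probability density $\phi\le1$, the function $(K\sigma_\circ)^m\phi$ is within $d^{-0.1}$ in $L^1$ of a constant.*

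*Proof.* Divide each block and its mirror image into equal *cells* of length in $[r_A/8,r_A/4]$. Let $\Pi$ average over cells. We first show that, for $f$ constant on cells with mean zero and norm one,
$$\mathcal E_\pm:=1\mp\langle f,\sigma_\circ f\rangle\gtrsim1.\tag{4.4}$$
This quantity is $\frac12\int(f\mp f\circ\sigma)^2$ over the surviving rectangles, plus $\int f^2$ over the killed ones.

Cell boundaries divide a surviving rectangle into at most three vertical strips. For each of its ends $e$, let $f_e$ be the value of $f$ at that end of the widest strip. For an end of a killed rectangle, use the value at any of its points. By (G1) and Cheeger's inequality, for some constant $a$,
$$\sum_e(f_e-a)^2\lesssim\sum_e(f_e-f_{e+1})^2+\sum_e(f_e\mp f_{\sigma e})^2\tag{4.5}$$
holds with the upper sign. It holds with the lower sign and $a=0$, because going around a vertex uses $\sigma$ three times.

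Neighbouring values agree except near cell boundaries and killed ends. Treat the edges narrower than $1/t$ using (G4). The right side of (4.5) is then $\lesssim t\mathcal E_\pm+t^{-1/2}+d^{-0.2}$.

By (4.1), a cell less than half covered by killed ends contains $\gtrsim r_A$ ends. The other cells have total length $o(d)$ and carry at most $2\mathcal E_\pm$ of $\int f^2$. Take $t$ to be a large absolute power of $L$. If $\mathcal E_\pm\le t^{-2}$, then $f$ is within $o(1)$ in $L^2$ of a constant, a contradiction. This proves (4.4).

The kernel $K$ dominates $\frac1{16}$ times $\Pi$ composed with a length-preserving permutation of cells. Hence the compression of $K\sigma_\circ K$ to mean-zero functions has norm at most $1-L^{-C}$. The killed ends have relative length at most $d^{-0.4}$. In normalized $L^2$, two steps therefore contract the nonconstant part of a density by $1-L^{-C}$, with additive error $O(d^{-0.2})$. Iterating proves the lemma. ∎

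Let $U$ now denote the union of both ends of all rectangles having an end within $d^{0.64}$ places of a tip. Call $x\notin U$ *safe* if:

- $x$ is not in a spring, and $y_0\notin\mathcal B$;
- each wide end $e$ within $d^{0.51}$ of $\rho y_0$ is not a spring and has $\sigma e$ disjoint from $\mathcal B$.

There are $\lesssim1$ such ends $e$. By (G6), any fixed $x\notin U$ is unsafe with probability $\lesssim d^{-4\eta}$ over $\xi$.

**Proposition 4.4.** *Let $x$ be safe.*

(a) *For $m_*+2\le m\le M$, the law of $T^mx$ is within $O(\gamma)$ of uniform in total variation.*

(b) *With probability $1-O(\gamma)$, every $L$ consecutive steps among the first $M$ cross a rectangle of height $\gtrsim1$.*

*Proof.* The point $x_1$ is uniform on a window. If it lies in a wide end, then $y_1\notin\mathcal B\cup\mathcal W$, by safety and (G6). If $y_1$ is in a new footprint, $x_2$ is conditionally uniform on a window. If it is in the same footprint, then $x_2=\text{const}-2\theta_A$, because $\sigma$ reverses orientation.

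So after at most two steps the orbit is in a non-wide end. Conditionally, its density is $O(1/r_A)$ on $\lesssim1$ windows. From there the proof of Lemma 4.2 applies, and Lemma 4.3 gives (a).

By (G4) and (4.1), each subsequent regular step has conditional probability at least $\frac12$ of entering a rectangle of height $\gtrsim1$. This gives (b). ∎

## 5 The upper bound

This section proves Theorem 1.3. Let $c$ span the top Oseledets line of $H_+$, or of $H_-$ modulo the tautological line of exponent $1$. Define
$$\tilde N(c)=\min_v\big(N(v)+\Lambda^{1/2}N(v1_U)\big),$$
where $v$ ranges over representatives of $c$ modulo $h$. These lie in a space $V$ of dimension at most three.

Sample a reference, resample it, and perform an induction step from the resampled surface. By Lemma 2.2, resampling does not change $V$. We show that, before flowing, induction w.h.p. multiplies $\tilde N$ by $\lesssim\Lambda^{-1/2}$. We may assume that all three slits are good.

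**Unsafe points.** Let $\Sigma$ be the set of $x$ such that $x$ and $\sigma x$ are safe. Apply Markov's inequality over $\xi$ to an orthonormal basis of $V$. W.h.p., for every $v\in V$, the springs and the set $\Sigma^c\setminus U$ carry at most a fraction $d^{-2\eta}$ of $N(v)^2$. Resampling preserves the joint law with $\xi$, so the bound on the springs also holds after resampling. In particular, resampling changes $\tilde N$ by a factor $1+o(1)$.

Let $v$ be a minimizer for the reference. Choose $a$ so that $v_1=(v-ah)1_\Sigma$ has integral zero. Then $N(v_1)\le N(v)$. The set $U$ carries a fraction $\lesssim d^{-0.3}$ of the area. So the remainder $v_2=v-ah-v_1$ satisfies
$$N(Bv_2)\le N(v_2)\le N(v1_U)+O(d^{-\eta})N(v).\tag{5.1}$$

**Safe points.** Proposition 4.4(a), measure preservation and the Schur test give
$$|\mathbb E\langle v_1,v_1\circ T^m\rangle|\le C\sqrt\gamma\,\|v_1\|_2^2\qquad(m_*+2\le m\le M).$$
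Since $h\lesssim1$, the Birkhoff sums satisfy $\mathbb E\|S_mv_1\|_2^2\lesssim mN(v)^2$ for $m\le M$. Decomposing sums dyadically gives
$$\mathbb E\int\max_{m\le M}\frac{(S_mv_1)^2}m\lesssim N(v)^2 .$$

Call a tower *tame* if it has at most $M$ steps and every $L$ consecutive steps include a height $\gtrsim1$. All towers have height $\lesssim\Lambda$, by (G5) for $I'$. Apply Proposition 4.4(b) in both directions. A point of $\Sigma$ then lies in a non-tame tower, with $I'$ good, with probability $O(\gamma)$. So w.h.p. these towers contribute at most $\sqrt\gamma\,N(v)^2$ to $N(Bv_1)^2$.

For a tame tower with $m$ steps,
$$\frac{(S_mv_1)^2}{S_mh}\lesssim S_{\lceil L\rceil}(v_1^2/h)+\frac{(S_mv_1)^2}m .$$
Each point belongs to $\mathcal C'$ with probability at most $2/\Lambda$. Hence, w.h.p.,
$$N(Bv_1)\lesssim\Lambda^{-1/2}N(v).\tag{5.2}$$

**The new tips.** Consider the vertical segment of length $\Lambda L^{O(1)}$ around any fixed point. It crosses $\lesssim\Lambda d^{1/3}$ rectangles of height at least $d^{-1/3}$, counted with multiplicity. Its other crossings with $I$ lie in $\lesssim d^{1/3}$ ends, of total length $\lesssim d^{2/3}$.

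The tower through the point can belong to the new set $U'$ only if an endpoint of $I'$ falls within $d^{0.65}$ of one of these crossings. This has probability at most $d^{-0.01}$. So, w.h.p.,
$$N\big(1_{U'}B(v-ah)\big)\le\Lambda^{-1}N(v).\tag{5.3}$$

*Proof of Theorem 1.3.* By (5.1)–(5.3), a full induction step w.h.p. multiplies $\tilde N$ by at most $L^C\Lambda^{1/2}$. It never multiplies it by more than $2\Lambda^{3/2}$. By Lemma 2.3, the exponent is at most $\frac12+C\varepsilon/\delta^2+o(1)$, with $C$ absolute. Let $\varepsilon\to0$. ∎

## 6 The lower bound

This section proves Theorem 1.4. Let $k=\lfloor d^{1-\delta}\rfloor$ and $W=d^{\delta/10}$. Let $E\subset L^2(\mathcal C)$ be the $(k+1)$-dimensional space of representatives of the top $k$ Oseledets lines in $H_\pm$. It is $\sigma$-invariant, and $\sigma=\mp1$ on a hyperplane in it. Let $X$ be the compression of $\mp2\rho$ to $E$, so that $\|X\|\le2$. Let $\varphi$ be the proportion of eigenvalues of $X$ that are at most $-\frac12$.

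For operators, write $A\approx A'$ if w.h.p. their difference is a sum of an operator of rank $o(k)$ and an operator of Hilbert–Schmidt norm $o(\sqrt k)$.

Sample a reference and resample it as before. Let $E^\circ\subset E$ consist of the functions vanishing on springs and on rectangles narrower than $d^{-4\delta}$. It has codimension $o(k)$ and does not depend on the shifts. Its orthogonal projection $P$ has a kernel with
$$p(x):=P(x,x)=\int P(x,x')^2dx'\le d^{4\delta},\qquad\int p\le k+1.$$

Let $\mathcal R$ be the set of starts whose orbit is regular and has $x_1,\dots,x_M$ in ends of width at most $W$. The non-starts have length at most $d^{1-\eta}$. By (G4) and Lemma 4.2, each start lies outside $\mathcal R$ with probability $\lesssim M/W$. Thus
$$\mathbb E\int_{\mathcal R^c}p\lesssim kM/W.\tag{6.1}$$

### 6.1 Two orbits

**Lemma 6.1.** *There is a symmetric relation $\sim$ on starts, independent of the shifts, whose sections have length $O(W^2)$, with the following property. If $x\not\sim x'$, then except with probability $\lesssim M/W$, both lie in $\mathcal R$, and for $i,j\le M$ no $y_i$ is close to $y'_j$ unless $i=j=0$.*

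*Proof.* Suppose $y_0,y_0'$ are in the same footprint. Let $\Theta(x,x')$ be the event that $x_1,x_1'$ lie in ends of width at most $W$ and $y_1,y_1'$ are close. Declare $x\sim x'$ if $|y_0-y_0'|\le W$ or $\mathbb P(\Theta(x,x'))\ge1/W$. Starts with different footprints are unrelated.

Unrelated orbits separate at the first step, outside the allowed probability. They then use different shifts. Revealing them alternately, as in Lemma 4.2, proves the stated property.

To bound a section, take $x,x',x''$ whose first crossings are in one footprint and more than $W$ apart. On $\Theta(x,x')\cap\Theta(x,x'')$, two of their next crossings lie on the same side of the slit, within $2d^{1-\eta/2}$. These two orbits entered different ends, at points whose difference does not depend on the shift.

Cut the range of the shift into pieces of length $d^{\eta/5}$, and apply (G3) to each resulting pair of arcs. The intersection has probability $\lesssim Wd^{-\eta/5}$. At most $O(W)$ events of probability at least $1/W$ can have such small pairwise intersections. So the section is covered by $O(W)$ sets of length $2W$. ∎

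### 6.2 Spreading of mass

Fix a partition of $\mathcal C$ into arcs of length about $d^{1/4}$. Call $q$ *admissible* if $0\le q\le d^{5\delta}$ and $\int q=O(k)$. Call it *coarse* if it is also constant on these arcs. The shifts range over longer intervals, so $Kq$ is dominated by a coarse function whenever $q$ is admissible.

Let $\sigma_W$ be $\sigma$ restricted to ends of width at most $W$. Let $p_m$ be the image of the density $p1_{\mathcal R}$ under $x\mapsto y_m$.

**Lemma 6.2.** (a) *For coarse $q,q'$, we have $\langle q,\sigma_Wq'\rangle\lesssim Wk^2/d$.*

(b) *For $1\le m\le M$, we have $\mathbb E\sup_{q\text{ coarse}}\langle p_m,q\rangle\lesssim MWk^2/d$.*

*Proof.* (a) Two unions of partition arcs, of lengths $\ell\le\ell'$, are joined by $\lesssim\ell\ell'/d+d^{0.9}$ edges. This is immediate if $\ell\le d^{0.9}$. Otherwise, split the second union into parts of length about $\ell$ and apply (G2). Now integrate over the level sets of $q$ and $q'$.

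(b) Colour each block red independently with probability $1/M$. For a regular orbit, the probability that $y_{m-1}$ is its first crossing in a red footprint is at least $1/(3M)$. By convexity, at a cost of $3M$ we may keep only such orbits.

Condition on the colouring and on the non-red shifts. The density arriving at $y_{m-1}$ is dominated by a fixed admissible function $q_0=\sum q_A$, where $q_A$ is supported in the footprint of $A$. The density of $y_m$ is then dominated by a sum of independent terms, one for each red block, with total mean $\sigma_WKq_0$. Part (a) handles the mean.

By (4.2), each term has average $\lesssim Wd^{5\delta-\eta/4}$ on every partition arc. After averaging over these arcs, the fluctuation of the sum has expected squared $L^2$ norm $\lesssim Wd^{5\delta-\eta/4}k$. Since $\|q\|_2^2=O(d^{5\delta}k)$, its contribution is smaller than $k^2/d$. ∎

### 6.3 Only the first correlation survives

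**Lemma 6.3.** *On $E$ we have $B^*B\approx1+X$. Moreover, $\mathbb E\operatorname{tr}X=o(k)$.*

*Proof.* Define $A_mv(x)=v(T^mx)$ if $Tx,\dots,T^mx\notin\mathcal C'$, and $A_mv(x)=0$ otherwise. Expanding the square on each tower gives
$$\|Bv\|_2^2=\|v\|_2^2+2\sum_{m\ge1}\langle v,A_mv\rangle .$$

As in §5, the points in towers of more than $M$ steps w.h.p. have length at most $\sqrt\gamma\,d$. By (G4) for $I'$, these towers form $\lesssim\gamma^{1/6}d=o(k)$ rectangles. Removing them changes the left side by rank $o(k)$. Restoring their points in the terms with $m\le M$ on the right costs at most $CM(\sqrt\gamma\,d^{1+4\delta})^{1/2}=o(\sqrt k)$ in Hilbert–Schmidt norm. So we may truncate the sum at $M$.

Since $\mathbb E\int_{\mathcal C'}p=O(k/\Lambda)$, the term $m=1$ gives $X$. For $2\le m\le M$, fix $I'$ and write
$$\|PA_mP\|_2^2=\iint P(x,x')\,P(x_m,x_m')\,\chi(x)\chi(x')\,dx\,dx',\tag{6.2}$$
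where $\chi$ is the indicator in $A_m$. By Cauchy–Schwarz and measure preservation, the events excluded in (6.1) and Lemma 6.1 contribute $\lesssim k\sqrt{M/W}$ in expectation.

For related pairs, use
$$2|P(x,x')P(x_m,x_m')|\le p(x)p(x_m)+p(x')p(x'_m).$$
Their contribution is $O(W^2)\,\mathbb E\int_{\mathcal R}p(x)p(x_m)\,dx$. The last two crossings use fresh shifts, so the expectation is at most $\langle Kq,\sigma_WKp\rangle$ for an admissible $q$. By Lemma 6.2(a), related pairs contribute $\lesssim W^3k^2/d$.

For unrelated pairs, work on the event that both orbits are regular through $y_{m-1},y'_{m-1}$, and that the last shift of $x'$ is used nowhere else. This event is determined without that shift. Average over it. The factor $P(x_m,x'_m)$ and the last indicator become a kernel evaluated at $(x_m,y'_{m-1})$.

This kernel is a sum of two products of $P$, $K$ and fixed indicators. Indeed, membership in $\mathcal C'$ can be read on the bottom side, which does not move. By (4.3), the kernel has $L^2$ norm $O(d^{0.3})$. Cauchy–Schwarz bounds this contribution by $O(\sqrt k\,d^{0.3})$.

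Thus $\mathbb E\|PA_mP\|_2^2\lesssim k\sqrt{M/W}$. Since $W$ exceeds $M^{100}$, we get $\sum_{m=2}^M\|PA_mP\|_2=o(\sqrt k)$ w.h.p.

Finally, the mean of the resampled gluing agrees with $K$ outside $\mathcal B$ and the springs. Hence
$$|\mathbb E\operatorname{tr}(P\rho P)|\le C\sqrt k\,\Big(\|K\|_2+\big(\textstyle\int_{\mathcal B}p\big)^{1/2}\Big)=o(k).$$
Passing from $E^\circ$ to $E$, and including references that are not good, changes the expectation by $o(k)$. ∎

### 6.4 Coboundaries do not persist

Use the induced slit $I'$ as a new reference and resample it, with fresh randomness. Let $X'$ and $\varphi'$ belong to the resulting surface, whose law is again $\nu$.

**Lemma 6.4.** *W.h.p., all but $(\varphi+o(1))k$ eigenvalues of $X'$ are $o(1)$.*

*Proof.* We measure lengths before flowing. Let $P',p',K'$ be the objects for the new reference, and let $\rho'$ be its resampled gluing.

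The $m$-th term in $Bv(y)$ is $v(\sigma x)$, where $x$ is the point with $y_m=y$. Define $B^\circ$ by deleting towers of more than $M$ steps, the term $m=0$, and the terms with $x\notin\mathcal R$. Also set it to zero on the new springs and the new set $\mathcal B$. By (6.1) and the bound on $p$, we have $B^\circ P\approx BP$. Note that $\|B^\circ\|\le M$. We claim that
$$P'\rho'B^\circ P\approx0.\tag{6.3}$$

Let $H$ be the kernel of $B^\circ P(B^\circ)^*$. The mean of the operator in (6.3) over the new shifts has Hilbert–Schmidt norm at most $Md^{0.3}$. By independence, its variance is at most the expectation of
$$\iint_{\text{same new footprint}}|H(y,y')|\,|P'(\rho'y,\rho'y')|\,dy\,dy'.\tag{6.4}$$
Call $y,y'$ related if $y=y_m$ and $y'=y'_{m'}$ for some $x\sim x'$ and $1\le m,m'\le M$. The sections of this relation have length $O(M^2W^2)$.

Points in the same new footprint are close for the old slit. By Lemma 6.1, the integral of $H^2$ over the unrelated pairs in (6.4) has expectation $\lesssim M^5k/W$ over the old shifts. By Cauchy–Schwarz, these pairs contribute $o(k)$ w.h.p.

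As in (6.2), the related pairs contribute at most
$$CM^2W^2\int H(y,y)\,K'p'(y)\,dy .$$
We have $H(y,y)\le M\sum_{m=1}^Mp_m(y)$, and $K'p'$ is dominated by a coarse function. To express this in the old reference coordinates, we translate within blocks and discard $\mathcal B$ and the springs, where $p_m$ vanishes. This preserves domination by a coarse function. By Lemma 6.2(b), the expectation is $\lesssim M^5W^3k^2/d=o(k)$. This proves (6.3).

By Lemma 6.3, $\|Bv\|_2\ge\frac12\|v\|_2$ on a subspace of $E$ of dimension at least $(1-\varphi-o(1))k$. The space $BE$ is the new space $E$, and resampling does not change it. After removing $o(k)$ more dimensions, (6.3) says that $X'$ has norm $o(1)$ on the image of this subspace. The lemma follows from the min-max principle for $(X')^2$. ∎

### 6.5 Proof of Theorem 1.4

By Lemma 6.4 and $\|X'\|\le2$, w.h.p.
$$\frac{\operatorname{tr}X'}k\le-\frac{\varphi'}2+2(\varphi-\varphi')+o(1).$$
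Take expectations. The left side has mean $o(1)$, and $\mathbb E\varphi'=\mathbb E\varphi$. Therefore $\mathbb E\varphi=o(1)$. By Lemma 6.3, w.h.p. all but $o(k)$ singular values of $B|_E$ are at least $\frac12$.

To control the remaining singular values, give $H^1(\hat S)$ the quotient norm $N$. Let $N^*$ be its dual under the intersection form. An induction step multiplies $N$ by at most $\Lambda$, so it multiplies $N^*$ by at least $1/\Lambda$.

On a good slit, $N^*$ is within a factor $d^{O(1)}$ of the quotient $L^2$ norm. Indeed, by (G5), both $N$ and $\|\cdot\|_2$ are polynomially equivalent to the supremum norm of representatives. Collapsing the two lifted slits gives a cell structure on $\hat S$ with two vertices, $2d$ edges and faces of bounded size. The cup product is therefore polynomially bounded. Conversely, loops of at most two edges generate homology and have bounded mutual intersection numbers, so pairing with their Poincaré duals recovers the norm.

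Since $B$ maps $v_0$ to the new $v_0$, it follows that all singular values of $B|_E$ are at least $d^{-O(1)}$ when both slits are good. So a full induction step w.h.p. increases the logarithm of the $L^2$ volume on $E$ by at least
$$\tfrac k2\log\Lambda-o(k\log d).$$

Perform a fixed number $J$ of steps. W.h.p. the logarithm of the $N^*$ volume on $E/\mathbf Rv_0$ increases by at least
$$\tfrac{Jk}2\log\Lambda-o(k\log d)-Ck\log d,$$
with $C$ independent of $J$. It always increases by at least $-Jk\log\Lambda$. Lemma 2.3 gives
$$\frac1k\sum_{i\le k}\lambda_i^\pm\ge\frac12-\frac C{J\delta^2}-o(1).$$
Let $g\to\infty$ and then $J\to\infty$. ∎

## 7 Proof of Theorem 1.1

Given $\theta<1$, choose $\delta\le10^{-8}$ with $0<\delta<1-\theta$, and let $k=\lfloor d^{1-\delta}\rfloor$. By Theorem 1.3, every exponent other than $\lambda_1^-$ is at most $\frac12+o(1)$. By Theorem 1.4, the first $k$ exponents of either sign have mean at least $\frac12-o(1)$. The exponents are decreasing, so
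$$\lambda^\pm_{\lfloor k/2\rfloor}\ge\tfrac12-o(1).$$
Since $g^\theta+1\le\lfloor k/2\rfloor$ for large $g$, the theorem follows. ∎
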